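\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Multicolor Ramsey numbers of blowups and degenerate graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $d$-degenerate $n$-vertex graph $F$ with chromatic number at most $h$ has $q$-color Ramsey number $r(F;q)\le q^{O_h(q+d)}n$. The best previous bound had the product $qd$ in place of the sum $q+d$. If $F$ contains a triangle, our bound determines $\log r(F;q)$ up to a factor depending only on $h$, for every number of colors.

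In particular, the blowups of a fixed graph $H$ containing a triangle satisfy $r(H[k];q)=q^{\Theta_H(q+k)}$ for all $q$ and $k$. Gir\~ao, Hunter, and Wigderson proved the bound $q^{O_H(k)}$ when $H$ is triangle-free and $k$ exceeds a large power of $q$, and conjectured it for $H=K_3$ and large $k$. We obtain it for every $H$, starting at the optimal threshold $k=\Omega(q)$. The main step shows that every $q$-coloring of a large $K_N$ has $h$ sets of size $q^{-O_h(q)}N$ across which a $q^{-O_h(1)}$ proportion of the $h$-tuples are cliques of one color.
\end{abstract}

\section{Introduction}
\subsection{Background and main results}
The \emph{Ramsey number} $r(F;q)$ is the smallest $N$ for which a monochromatic copy of the graph $F$ appears whenever the edges of $K_N$ are colored with $q$ colors. It can be large because $F$ is dense: we have $r(K_{k,k};q)=q^{\Theta(k)}$ for $k\ge2$ \cite{CG}. It can also be large because $F$ is not bipartite: we have
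\begin{equation}\label{eq:triangle}
r(K_3;q)=q^{\Theta(q)}.
\end{equation}
The upper bound in \eqref{eq:triangle} is classical, while the lower bound is a recent result of OpenAI; see Steiner \cite{Steiner} for a proof and an extension. For complete graphs the two exponents multiply, as the Erd\H os--Szekeres bound $r(K_k;q)\le q^{qk}$ \cite{ES} is now known to be tight up to a constant in the exponent \cite{cliques}.

What happens in between? The basic examples are the \emph{blowups} $H[k]$ of a fixed graph $H$, in which each vertex becomes $k$ independent vertices and each edge becomes a $K_{k,k}$. Gir\~ao, Hunter, and Wigderson showed that sufficiently large blowups of triangle-free graphs are no more expensive than bipartite graphs.

\begin{theorem}[Gir\~ao--Hunter--Wigderson \cite{GHW}]\label{thm:GHW}
If $H$ is triangle-free with $h$ vertices, $q\ge2$, and $k\ge100^hq^{4h^2}$, then $r(H[k];q)\le q^{O_H(k)}$.
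\end{theorem}

They conjectured that $r(K_{k,k,k};q)\le q^{O(k)}$ as well, provided $k$ is large in terms of $q$. They suggested that the same should be true for all graphs of bounded chromatic number, and raised the question of how large $k$ really has to be.

The issue arises equally for sparse graphs. A graph is \emph{$d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbors, and its \emph{degeneracy} is the least such $d$. Lee \cite{Lee} proved the Burr--Erd\H os conjecture that graphs of bounded degeneracy have linear Ramsey numbers. Very recently, Chen and Lin \cite{CL} showed that
\begin{equation}\label{eq:CL}
r(F;q)\le q^{O(hqd)}n
\end{equation}
for every $d$-degenerate $h$-colorable graph $F$ on $n$ vertices. For graphs of maximum degree $\Delta$, Dragani\'c and Sudakov \cite{DS} proved the bound $2^{O_q(\Delta)}n$, and pointed to the problem of letting $q$ and $\Delta$ grow together.

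Our main result says that when the chromatic number is bounded, the cost of the colors and the cost of the density add in the exponent.

\begin{theorem}\label{thm:main}
For every $h\ge2$ there is a constant $C_h$ such that the following holds for all $q\ge2$ and $d,n\ge1$. If $F$ is a $d$-degenerate $n$-vertex graph with $\chi(F)\le h$, then
\[
r(F;q)\le q^{C_h(q+d)}\,n.
\]
Moreover, in every $q$-coloring of a complete graph on at least this many vertices, a single color contains all such graphs $F$.
\end{theorem}

The heart of the proof is a statement about colorings alone. As in \cite{GHW}, disjoint nonempty vertex sets $V_1,\dots,V_h$ form a \emph{$\gamma$-inflation of $K_h$} if at least $\gamma|V_1|\dotsm|V_h|$ tuples in $V_1\times\dots\times V_h$ are cliques.

\begin{theorem}\label{thm:inflation}
For every $h\ge2$ there is a constant $C$ such that the following holds for all $q\ge2$ and $N\ge q^{Cq}$. In every $q$-coloring of $E(K_N)$, some color contains a $q^{-C}$-inflation of $K_h$ whose parts have size at least $q^{-Cq}N$.
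\end{theorem}

In \cite{GHW}, inflations were found with parts of relative size $q^{-100^hq^{4h^2}}$. That paper closes by asking for relative size $q^{-O_h(q)}$. It reports $q^{-O(q\log^2q)}$ for $h=3$, and leaves open even $q^{-q^{1+o(1)}}$ for $h=4$. Theorem~\ref{thm:inflation} achieves the requested size for all $h$. (The question in \cite{GHW} is phrased for ``rich'' inflations, which satisfy a finer density condition. We obtain density $q^{-O_h(1)}$, which is what the application to Ramsey numbers requires.)

\subsection{Discussion and corollaries}
Theorem~\ref{thm:main} is tight for each individual graph that contains a triangle.

\begin{corollary}\label{cor:tight}
Let $F$ be an $n$-vertex graph with degeneracy $d$ and $\chi(F)\le h$. If $F$ contains a triangle, then for all $q\ge2$,
\[
\log r(F;q)=\Theta_h\big((q+d)\log q+\log n\big).
\]
\end{corollary}

Indeed, $r(F;q)\ge n$, and $r(F;q)\ge q^{\Omega(q)}$ by \eqref{eq:triangle}. Also, $F$ has a subgraph with $v\ge3$ vertices and minimum degree $d\ge2$. A random coloring of $K_N$ has on average at most $N^vq^{1-vd/2}\le(Nq^{-d/3})^v$ monochromatic copies of this subgraph, so $r(F;q)\ge q^{d/3}$. For blowups we get the following, which contains the conjecture of \cite{GHW}.

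\begin{corollary}\label{cor:blowup}
For every graph $H$ and all $q\ge2$ and $k\ge1$, we have $r(H[k];q)\le q^{O_H(q+k)}$. If $H$ contains a triangle, then $r(H[k];q)=q^{\Theta_H(q+k)}$. In particular,
\[
r(K_{k,k,k};q)=q^{\Theta(q+k)}.
\]
\end{corollary}

Thus the conclusion of Theorem~\ref{thm:GHW} holds for every $H$ once $k\ge q$, and if $H$ contains a triangle it fails for $k=o(q)$. At the other end of the range, forcing a monochromatic $K_{q,q,q}$ takes only polynomially more vertices than forcing one monochromatic triangle.

The size of the parts in Theorem~\ref{thm:inflation} is also optimal for $h\ge3$, up to the constant. Take a $(q-1)$-coloring of $K_m$ without monochromatic triangles, where $m=q^{\Omega(q)}$. Blow it up to $N$ vertices and use the last color inside the classes. Every monochromatic $K_h$ lies in one class, so the parts of a $q^{-C}$-inflation have size at most $q^CN/m$.

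To pass from an inflation to a blowup, we need a counting version of Nikiforov's theorem \cite{Nik} in which the dependence on the density $\gamma$ is logarithmic. Logarithmic dependence was proved for triangle-free graphs in \cite{GHW}, whereas the bound of Fox, Wigderson, and Zhou \cite{FWZ} for general graphs gives blowups of order $\gamma^{1/2+o(1)}\log n$. We prove what we need as Proposition~\ref{prop:count}, and record its usual form here.

\begin{corollary}\label{cor:nikiforov}
For every $h\ge2$ there is $c>0$ with the following property. If $H$ has $h$ vertices and $e^{-c\sqrt{\log n}}\le\gamma\le\frac12$, then every $n$-vertex graph with at least $\gamma n^h$ copies of $H$ contains $H[k]$ for some $k\ge c\log n/\log(1/\gamma)$.
\end{corollary}

\subsection{Organization}
Section~\ref{sec:outline} outlines the arguments and their sources. Section~\ref{sec:prelim} contains analytic lemmas that are used twice. Theorem~\ref{thm:inflation} is proved in Section~\ref{sec:inflation} and Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:conclusion} lists what remains open.

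Logarithms are natural. Averages over a finite set are uniform unless a measure is named. We write $N(P)$ for the common neighborhood of the vertices in a set or tuple $P$.

\section{Proof outlines}\label{sec:outline}
\subsection{Proof sketch of Theorem \ref{thm:inflation}}
As in \cite{GHW}, we grow a partial inflation $X_{c,1},\dots,X_{c,j_c}$ for each color $c$, together with a common supply of vertices $y$ that extend many cliques in all of them. If many edges $yy'$ of color $c$ extend many of the \emph{same} cliques, then the supply provides a new part for color $c$. Otherwise one looks for a density increment. The difficulty is that the supply may shrink by only $q^{O_h(1)}$ per color, while a single increment for a single color can already cost that much.

We therefore do not treat the colors one at a time. We maximize one potential that multiplies the contributions of all colors. Maximality rules out increments that gain a little in many colors at once, and this bounds the second moment of the product of all normalized codegrees of a pair $y,y'$. These codegrees are positive semidefinite kernels, which gives a lower bound on the first moment; positivity is used in a similar way in the geometric lemma of Balister et al.\ \cite{BBC}. It follows that, for a proportion at least $1/(8q)$ of the pairs, \emph{every} part of every color has normalized codegree $\Omega_h(q^{-1/4})$.

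It remains to find many cliques inside these common neighborhoods. The potential charges very little for shrinking the parts, so they are highly pseudorandom with respect to each other, although they are only weakly pseudorandom with respect to the supply. An asymmetric form of the decoupling and positivity argument of Kelley and Meka \cite{KM} and Kelley, Lovett, and Meka \cite{KLM} lets the strong property compensate for the weak one. The resulting count is related to the sparse counting lemma of Filmus, Hatami, Hosseini, and Kelman \cite{FHHK}.

\subsection{Proof sketch of Theorem \ref{thm:main}}
Inside the inflation we count copies of $K_h[k]$. We use the scheme of \cite{FWZ}: choose one vertex at a time, and after each choice pass to subsets maximizing (clique density)$\,\cdot\,$(size)$^{1/(2T)}$. The lemmas of Section~\ref{sec:prelim} show that a step loses only a factor $1-O_h(\log(1/\gamma)/T)$ in this quantity, so we may take $T=O_h(k)$.

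A random copy of $K_h[8d]$ then supplies the sets needed for many-sided dependent random choice, in the spirit of \cite{AKS}. We embed $F$ by a random greedy procedure, analyzed by Lee's comparison argument \cite{Lee}. To keep the embedding injective, we reserve separate host vertices for each range of codegrees.

\section{Preliminary lemmas}\label{sec:prelim}
Throughout, $T$ is a positive integer, $\tau=1/(2T)$, and $M\ge8$. For functions on a finite set $X$, let $\ip uv=\E_xu(x)v(x)$ and $\|u\|_1=\E_x|u(x)|$. A \emph{density} is a function $u\ge0$ with $\|u\|_1=1$. Our random densities take finitely many values, and $u'$ denotes an independent copy of a random density $u$.

The first lemma is the form in which we use the argument of \cite{KM,KLM}.

\begin{lemma}\label{lem:two}
Let $u,v$ be independent random densities on $X$, and let $1\le m\le S,T$ be integers. Then
\[
\E(\ip uv-1)^m\le\left(\frac{\E\ip u{u'}^S}{\binom Sm}\cdot\frac{\E\ip v{v'}^T}{\binom Tm}\right)^{1/2}.
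\]
\end{lemma}
\begin{proof}
Define $U_\ell$ on $X^\ell$ by $U_\ell(x_1,\dots,x_\ell)=\E\prod_i(u(x_i)-1)$, and define $V_\ell$ similarly. Since $\ip uv-1=\ip{u-1}{v-1}$, the left side equals $\ip{U_m}{V_m}\le\|U_m\|_2\|V_m\|_2$. In the same way,
\[
\E\ip u{u'}^S=\E\big(1+\ip{u-1}{u'-1}\big)^S=\sum_{\ell=0}^S\binom S\ell\|U_\ell\|_2^2\ge\binom Sm\|U_m\|_2^2,
\]
and likewise for $v$.
\end{proof}

\begin{definition}
A random density $g$ on $X$ is \emph{$(T,M)$-spread} if $\|g\|_\infty\le M$ always, and $\E\ip gu^T\le M\|u\|_\infty$ for every fixed density $u$ on $X$.
\end{definition}

Although this definition consists of upper bounds, it controls the lower tail of a product.

\begin{lemma}\label{lem:product}
Let $g_1,\dots,g_j$ be independent $(T,M)$-spread densities on $X$, where $j\ge0$. Put $w=g_1\dotsm g_j$, $Z=\|w\|_1$, and $D=100^j$, and let $s\ge\log M$.
\begin{enumerate}[(a)]
\item $\E Z^m\le M^{j^2}$ for every integer $0\le m\le T$.
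\item $\P(Z<1-Ds/T)\le e^{-s}$.
\item If $Ds\le T/2$, and $v$ is distributed as $w/Z$ conditioned on $Z\ge1-Ds/T$, then $\E\ip v{v'}^T\le e^{5Ds}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Everything is trivial for $j=0$. For $j\ge1$, write $w_0=g_1\dotsm g_{j-1}$ and $Z_0=\|w_0\|_1$.

For (a), let $m\ge1$ and condition on $w_0$. If $Z_0=0$, then $Z=0$. Otherwise $w_0/Z_0$ is a density, and by Jensen's inequality and spreadness,
\[
\E_{g_j}\ip{g_j}{w_0/Z_0}^m\le\big(M\|w_0/Z_0\|_\infty\big)^{m/T}\le M^j/Z_0.
\]
By induction, $\E Z^m\le M^j\E Z_0^{m-1}\le M^{j+(j-1)^2}\le M^{j^2}$.

Next, (b) implies (c) for the same $j$. The conditioning event has probability at least $1/2$, and $Z^{-T}\le e^{2Ds}$ on it. Applying (a) to $2j$ densities gives $\E\ip v{v'}^T\le4e^{4Ds}M^{4j^2}\le e^{5Ds}$.

Finally, we deduce (b) from (b) and (c) for $j-1$, applied with $2s$ in place of $s$. We may assume $Ds\le T$. Put $D_0=D/100$. The event $Z_0\ge1-2D_0s/T$ fails with probability at most $e^{-2s}$. Conditioned on this event, $v=w_0/Z_0$ satisfies $\E\ip v{v'}^T\le e^{10D_0s}$. Also $\E\ip{g_j}{g_j'}^T\le M^2\le e^{2s}$. As $s\ge2$, there is an even integer $m$ with $6D_0s\le m\le7D_0s\le T$. Lemma~\ref{lem:two} gives
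\[
\E(\ip{g_j}v-1)^m\le e^{(1+5D_0)s}(m/T)^m\le(em/T)^m.
\]
By Markov's inequality, $\ip{g_j}v<1-e^2m/T$ with probability at most $e^{-m}\le e^{-2s}$. So, with probability at least $1-2e^{-2s}\ge1-e^{-s}$,
\[
Z=Z_0\ip{g_j}v\ge1-(2+7e^2)D_0s/T\ge1-Ds/T.\qedhere
\]
\end{proof}

Our maximality arguments give inequalities for sets. The next lemma extends them to functions.

\begin{lemma}\label{lem:layer}
Let $\Lambda(u_1,\dots,u_j)$ be defined for nonnegative functions $u_i$ on $X_i$, and be positively homogeneous and subadditive in each argument. If $\lambda\ge0$ and $\Lambda(\one_{S_1},\dots,\one_{S_j})\le\lambda\prod_i(|S_i|/|X_i|)^{1-\tau}$ for all $S_i\subseteq X_i$, then
\[
\Lambda(u_1,\dots,u_j)\le\lambda\prod_i\|u_i\|_\infty^\tau\|u_i\|_1^{1-\tau}.
\]
\end{lemma}
\begin{proof}
Using its level sets, write a function $u\ge0$ on $X$ as $\sum_ka_k\one_{S_k}$ with $a_k\ge0$ and $\sum_ka_k=\|u\|_\infty$. By concavity, $\sum_ka_k(|S_k|/|X|)^{1-\tau}\le\|u\|_\infty^\tau\|u\|_1^{1-\tau}$. Expand each argument of $\Lambda$ in this way.
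\end{proof}

\begin{definition}
A \emph{box} is a product $B=X_1\times\dots\times X_j$ of nonempty finite sets. A probability measure $\pi$ on $B$ is \emph{$T$-balanced} if $\pi(B')\le(|B'|/|B|)^{1-\tau}$ for every box $B'\subseteq B$.
\end{definition}

\begin{lemma}\label{lem:marginal}
Let $\pi$ be $T$-balanced on $B$, and suppose each point has measure at most $M/(2|B|)$. Fix $i\ne\ell$. For every $z\in X_\ell$, the density
\[
\Gamma_{i\ell}^z(x)=|X_i|\,\pi(x_i=x\mid x_\ell=z)
\]
on $X_i$ is well defined. If $z$ is uniformly random, then $\Gamma_{i\ell}^z$ is $(T,M)$-spread.
\end{lemma}
\begin{proof}
If $S\subseteq X_\ell$ has relative size $\sigma$, then $\pi(x_\ell\notin S)\le(1-\sigma)^{1-\tau}\le1-(1-\tau)\sigma$. Thus $\pi(x_\ell\in S)\ge(1-\tau)\sigma$. In particular $\pi(x_\ell=z)\ge1/(2|X_\ell|)$, so $\Gamma_{i\ell}^z$ is defined and is at most $M$.

Fix a density $u$, and let $\psi(z)=\ip{\Gamma_{i\ell}^z}u=\E_\pi[u(x_i)\mid x_\ell=z]$. For $a>0$, take $S=\{z:\psi(z)^T\ge a\}$. By Lemma~\ref{lem:layer},
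\[
a^{1/T}(1-\tau)\sigma\le\E_\pi[u(x_i)\one_S(x_\ell)]\le\|u\|_\infty^\tau\sigma^{1-\tau}.
\]
Since $(1-\tau)^{-1/\tau}\le4$, this gives $\sigma\le4\|u\|_\infty/a^2$. Therefore
\[
\E_z\psi(z)^T\le\int_0^\infty\min\{1,4\|u\|_\infty/a^2\}\,da=4\|u\|_\infty^{1/2}\le M\|u\|_\infty.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:inflation}}\label{sec:inflation}
Fix $h,q\ge2$, and define
\[
R_0=1,\qquad M_j=q^{h+2}R_j,\qquad R_{j+1}=M_j^{4h^2},\qquad M=M_h.
\]
For $j\le h$, these are powers of $q$ whose exponents are bounded in terms of $h$. Let $A\ge8h$ be an even integer that is sufficiently large in terms of $h$. Let $T=A'q$, where the integer $A'$ is sufficiently large in terms of $h$ and $A$. Neither $A$ nor $A'$ depends on $q$. Put $\delta=(2hq)^{-1/4}$. By the choice of $A'$, we may assume
\begin{equation}\label{eq:parameters}
A\le T,\qquad M^{Aq\tau}\le q,\qquad\frac{4A}{\delta^2T}\le q^{-1/2}.
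\end{equation}
Fix a $q$-coloring of the complete graph on a set $V$ of $N\ge32qM^{Aq}$ vertices. Note that $32qM^{Aq}=q^{O_h(q)}$.

A \emph{configuration} assigns to each color $c$ a \emph{level} $j_c\in\{0,\dots,h\}$ and a box $B_c=X_{c,1}\times\dots\times X_{c,j_c}\subseteq V^{j_c}$. The sets may overlap. Let $\beta_c=|B_c|/N^{j_c}$. For $y\in V$, let $p_c(y)$ be the proportion of $\mathbf x\in B_c$ such that $(\mathbf x,y)$ is a clique of color $c$ on $j_c+1$ distinct vertices. At level zero, $\beta_c=p_c(y)=1$. Define
\[
f_c(y)=R_{j_c}\,\beta_c^\tau\,p_c(y)\qquad\text{and}\qquad\Phi=\E_{y\in V}\prod_{c=1}^qf_c(y)^A.
\]

From now on, fix a configuration that maximizes $\Phi$. Setting all levels to zero shows that $\Phi\ge1$. Hence
\[
\nu(y)=\frac1{N\Phi}\prod_cf_c(y)^A
\]
is a probability measure on $V$ with $\nu(y)\le M^{Aq}/N$. If another configuration has functions $\tilde f_c$, then maximality gives
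\begin{equation}\label{eq:compare}
\E_{y\sim\nu}\prod_c\big(\tilde f_c(y)/f_c(y)\big)^A\le1.
\end{equation}
For example, resetting one color $c$ to level zero yields
\begin{equation}\label{eq:reset}
\E_{y\sim\nu}f_c(y)^{-A}\le1.
\end{equation}

\begin{proposition}\label{prop:level}
Some color has level $h$.
\end{proposition}

We first check that this implies the theorem.

\begin{proof}[Proof of Theorem \ref{thm:inflation}]
Suppose $j_c=h$. By \eqref{eq:reset}, some $y$ has $f_c(y)\ge1$, so $p_c(y)\ge1/R_h$ and $\beta_c\ge R_h^{-2T}$. Thus $B_c$ contains at least $|B_c|/R_h$ cliques of color $c$, and each $X_{c,i}$ has size at least $q^{-O_h(q)}N$. Split $V$ at random into $h$ classes, and let $V_i$ be the intersection of $X_{c,i}$ with the $i$th class. For some outcome, $V_1\times\dots\times V_h$ retains at least $h^{-h}|B_c|/R_h$ cliques. These sets form an $(h^{-h}/R_h)$-inflation, and necessarily $|V_i|\ge h^{-h}|X_{c,i}|/R_h$.
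\end{proof}

For the rest of the section, suppose for a contradiction that all levels are less than $h$. We will raise the level of one color and violate \eqref{eq:compare}.

\subsection{Consequences of maximality}
Let $Y$ be the set of $y$ with $f_c(y)\ge1/q$ for every $c$. By \eqref{eq:reset} and Markov's inequality, $\nu(Y)\ge1-q^{1-A}\ge1/2$. Let $\nu_0$ be $\nu$ conditioned on $Y$, so that $\nu_0\le2\nu$.

For $y$ in the support of $\nu$, let $\pi_c^y$ be the uniform measure on the tuples counted by $p_c(y)$. Define
\[
\pi_c=\E_{y\sim\nu}\pi_c^y\qquad\text{and}\qquad g_{c,i}^y(x)=|X_{c,i}|\,\pi_c^y(x_i=x)\quad(1\le i\le j_c).
\]
Thus $g_{c,i}^y$ is a density on $X_{c,i}$, supported on neighbors of $y$ in color $c$. For $y\in Y$ we have
\begin{equation}\label{eq:gbound}
\|g_{c,i}^y\|_\infty\le1/p_c(y)\le qR_{j_c}\le M_{j_c}.
\end{equation}

\begin{lemma}\label{lem:stable}
\leavevmode
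\begin{enumerate}[(a)]
\item Each $\pi_c$ is $T$-balanced, and gives each point measure at most $R_{j_c}/|B_c|$.
\item Fix $i$ and a set $\mathcal C$ of colors of level at least $i$. For all densities $u_c$ on $X_{c,i}$,
\[
\E_{y\sim\nu_0}\prod_{c\in\mathcal C}\ip{g_{c,i}^y}{u_c}^A\le2\prod_{c\in\mathcal C}\|u_c\|_\infty^{A\tau}.
\]
In particular, for $y\sim\nu_0$, each $g_{c,i}^y$ is $(A,M)$-spread.
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $B_c$ by a box $B_c'\subseteq B_c$ multiplies $f_c(y)$ by $\pi_c^y(B_c')(|B_c'|/|B_c|)^{\tau-1}$. Doing so for all colors at once, \eqref{eq:compare} becomes
\begin{equation}\label{eq:subbox}
\Big\|\prod_c\pi_c^y(B_c')\Big\|_{L^A(\nu)}\le\prod_c\big(|B_c'|/|B_c|\big)^{1-\tau}.
\end{equation}
Shrinking just one box, and bounding the $L^1$ norm by the $L^A$ norm, shows that $\pi_c$ is $T$-balanced. Moreover, by \eqref{eq:reset},
\[
|B_c|\,\pi_c(\mathbf x)\le\E_\nu[1/p_c]\le R_{j_c}\E_\nu[1/f_c]\le R_{j_c}.
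\]

For (b), let $\Lambda((u_c)_{c\in\mathcal C})=\|\prod_{c\in\mathcal C}\ip{g_{c,i}^y}{u_c}\|_{L^A(\nu)}$. This is subadditive in each argument by Minkowski's inequality. Since $\ip{g_{c,i}^y}{\one_S}=\pi_c^y(x_i\in S)$, inequality \eqref{eq:subbox} gives the hypothesis of Lemma~\ref{lem:layer} with $\lambda=1$. Apply that lemma, take $A$th powers, and use $\nu_0\le2\nu$. The last assertion follows from \eqref{eq:gbound} and $A\tau\le1$.
\end{proof}

Define the normalized codegrees $K_{c,i}(y,y')=\ip{g_{c,i}^y}{g_{c,i}^{y'}}$. The next lemma controls all of them simultaneously.

\begin{lemma}\label{lem:pairs}
If $y,y'\sim\nu_0$ are independent, then with probability at least $1/(8q)$ we have $K_{c,i}(y,y')\ge\delta$ for all colors $c$ and all $i\le j_c$.
\end{lemma}
\begin{proof}
Let $\mathcal E$ be the event in question, and let $W=\prod_{c,i}K_{c,i}^4$. Both $K_{c,i}$ and $K_{c,i}-1=\ip{g_{c,i}^y-1}{g_{c,i}^{y'}-1}$ are positive semidefinite kernels. Pointwise products of such kernels are positive semidefinite, and so have nonnegative expectation. Hence $\E[QK_{c,i}]\ge\E Q$ for every positive semidefinite kernel $Q$. It follows that $\E W\ge1$, and that deleting the factor $K_{c,i}^4$ from $W$ does not increase its expectation. The latter gives
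\[
\E[W\one_{K_{c,i}<\delta}]\le\delta^4\,\E W.
\]
There are at most $hq$ pairs $(c,i)$, and $\delta^4=1/(2hq)$. Therefore $\E[W\one_{\mathcal E}]\ge\frac12\E W\ge\frac12$.

For each $i$, apply Lemma~\ref{lem:stable}(b) with $u_c=g_{c,i}^{y'}$ and average over $y'$. By \eqref{eq:gbound} and \eqref{eq:parameters},
\[
\E\prod_{c:\,j_c\ge i}K_{c,i}^A\le2M^{Aq\tau}\le2q.
\]
Since $A\ge8h$, H\"older's inequality yields
\[
\E W^2\le\prod_{i=1}^h\Big(\E\prod_{c:\,j_c\ge i}K_{c,i}^{8h}\Big)^{1/h}\le2q.
\]
By the Cauchy--Schwarz inequality, $\P(\mathcal E)\ge(1/2)^2/(2q)$.
\end{proof}

\subsection{Raising a level}
The probability that $y=y'$ is at most $2M^{Aq}/N\le1/(16q)$. By Lemma~\ref{lem:pairs} and the pigeonhole principle, there are a color $c$ and a set $\Omega\subseteq Y^2$ with
\[
(\nu_0\times\nu_0)(\Omega)\ge1/(16q^2)\ge q^{-6},
\]
such that every $(y,y')\in\Omega$ is an edge of color $c$ and has $K_{c,i}(y,y')\ge\delta$ for all $i\le j_c$. Fix this color, and put $j=j_c$.

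\begin{lemma}\label{lem:cliques}
Draw $(y,y')$ from $\nu_0\times\nu_0$ conditioned on $\Omega$, and independently draw $\mathbf x\in B_c$ uniformly. With probability at least $8^{-h}M_j^{-h(h+3)}$, the tuple $(\mathbf x,y,y')$ is a clique of color $c$.
\end{lemma}
\begin{proof}
We may assume $j\ge1$. By Lemmas~\ref{lem:stable}(a) and~\ref{lem:marginal}, the densities $\Gamma_{i\ell}^{x_\ell}$ obtained from $\pi_c$ are $(T,M_j)$-spread, and hence $(T,M)$-spread. On $X_{c,i}$ define
\[
u_i=\frac{g_{c,i}^y\,g_{c,i}^{y'}}{K_{c,i}(y,y')}\qquad\text{and}\qquad w_i=\prod_{\ell=i+1}^j\Gamma_{i\ell}^{x_\ell},
\]
and put $\xi_i=u_i(x_i)w_i(x_i)$. The function $u_i$ is a density bounded by $M_j^2/\delta\le M_j^3$, so $\xi_i\le M_j^{h+3}$. If $\xi_1\dotsm\xi_j>0$, then every pair in $(\mathbf x,y,y')$ is an edge of color $c$. It therefore suffices to prove that $\E[\xi_1\dotsm\xi_j]\ge8^{-h}$.

Let $\eps=\frac128^{-h}M^{-h(h+3)}$. We claim that for each $i$,
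\begin{equation}\label{eq:tail}
\P\big(\ip{u_i}{w_i}<1/4\big)\le\eps.
\end{equation}
Apply Lemma~\ref{lem:product} to $w_i$, with $s=\log(2/\eps)$ and $D=100^{j-i}$. Here $s=O_h(\log q)$, so $Ds\le T/2$ by the choice of $A'$. With probability at least $1-\eps/2$, we have $\|w_i\|_1\ge1-Ds/T\ge1/2$. Condition on the first of these inequalities. Then $v=w_i/\|w_i\|_1$ is independent of $u_i$ and satisfies $\E\ip v{v'}^T\le e^{5Ds}$.

For $u_i$ we use the much weaker Lemma~\ref{lem:stable}(b). Together with Lemma~\ref{lem:product}(a), it gives
\[
\E\ip{u_i}{u_i'}^A\le q^{12}\delta^{-2A}\,\E_{y_1,\dots,y_4\sim\nu_0}\big\|g_{c,i}^{y_1}g_{c,i}^{y_2}g_{c,i}^{y_3}g_{c,i}^{y_4}\big\|_1^A\le q^{12}\delta^{-2A}M^{16}.
\]
Now use Markov's inequality, Lemma~\ref{lem:two} with $m=S=A$, and \eqref{eq:parameters} to get
\[
\P\big(\ip{u_i}v<1/2\big)\le q^6M^8e^{5Ds/2}\left(\frac{4A}{\delta^2T}\right)^{A/2}\le q^6M^8e^{5Ds/2}\,q^{-A/4}.
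\]
Both $q^6M^8e^{5Ds/2}$ and $2/\eps$ are at most $q^{O_h(1)}$, with exponents that do not depend on $A$ or $A'$. The right side is thus at most $\eps/2$ by the choice of $A$. This proves \eqref{eq:tail}.

Let $E_i=\E[\xi_i\dotsm\xi_j]$, with $E_{j+1}=1$. Among $\xi_i,\dots,\xi_j$, only $\xi_i$ depends on $x_i$. Averaging over $x_i$ first,
\[
E_i=\E\big[\ip{u_i}{w_i}\,\xi_{i+1}\dotsm\xi_j\big]\ge\tfrac14\big(E_{i+1}-\eps M^{h(h+3)}\big)=\tfrac14\big(E_{i+1}-\tfrac128^{-h}\big).
\]
Downward induction gives $E_i\ge8^{-(j+1-i)}$, and so $E_1\ge8^{-h}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:level}]
By Lemma~\ref{lem:cliques}, if $y,y'\sim\nu_0$ and $\mathbf x\in B_c$ are independent, then $(\mathbf x,y,y')$ is a clique of color $c$ with probability at least
\[
\rho=q^{-6}8^{-h}M_j^{-h(h+3)}.
\]
Let $m=\lfloor N/(2M^{Aq})\rfloor\ge N/(4M^{Aq})$. Every point has $\nu_0$-measure at most $1/m$, so $\nu_0$ is a convex combination of uniform measures on $m$-element sets. Hence there is an $m$-element set $X\subseteq V$ such that the probability is still at least $\rho$ when $y'$ is instead uniform on $X$.

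Raise the level of $c$ to $j+1$, replace $B_c$ by $B_c\times X$, and leave the other colors unchanged. The new proportion $\tilde p_c$ satisfies $\E_\nu\tilde p_c\ge\rho/2$. By \eqref{eq:parameters}, $(m/N)^\tau\ge q^{-2}$. Since $p_c\le1$,
\[
\E_\nu\frac{\tilde f_c}{f_c}\ge\frac{R_{j+1}}{R_j}\cdot\frac{\rho}{2q^2}\ge\frac{R_{j+1}}{R_jq^{3h+9}M_j^{h(h+3)}}\ge\frac{M_j^{4h^2}}{M_j^{h^2+3h+4}}>1.
\]
By Jensen's inequality, this contradicts \eqref{eq:compare}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
We need two more ingredients. A \emph{homomorphic copy} of $K_h[k]$ is a sequence of $h$ lists of $k$ vertices, repetitions allowed, in which entries of different lists are always adjacent.

\begin{proposition}\label{prop:count}
For every $h\ge2$ there is a constant $C$ with the following property. Let $V_1,\dots,V_h$ form a $\gamma$-inflation of $K_h$, where $0<\gamma\le\frac12$, and let $k\ge\log(1/\gamma)$ be an integer. Then a proportion at least $\gamma^{Ck^2}$ of $V_1^k\times\dots\times V_h^k$ consists of homomorphic copies of $K_h[k]$.
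\end{proposition}

\begin{lemma}\label{lem:embed}
Let $h\ge2$, $d,n\ge1$, $s=8d$, and $b\ge100hd$. Let $G$ be a graph with $N\ge b^8n$ vertices and at least $h(d+1)b^{-s}N^{hs}$ homomorphic copies of $K_h[s]$. Then $G$ contains every $d$-degenerate $h$-colorable graph on $n$ vertices.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Color $E(K_N)$ with $q$ colors, where $N\ge q^{C_h(q+d)}n$. By Theorem~\ref{thm:inflation}, some color class $G$ contains a $\gamma$-inflation of $K_h$ with parts of size at least $\eta N$, where $\gamma=q^{-O_h(1)}\le\frac12$ and $\eta=q^{-O_h(q)}$. Let $s=8d$ and $k=\max\{s,\lceil\log(1/\gamma)\rceil\}$. Apply Proposition~\ref{prop:count}, and keep the first $s$ entries of each list. This shows that $G$ has at least $\eta^{hs}\gamma^{Ck^2}N^{hs}$ homomorphic copies of $K_h[s]$. Since $k^2=O_h(d^2+\log^2q)=O_h(d(q+d))$, we have
\[
\eta^{hs}\gamma^{Ck^2}\ge q^{-O_h(s(q+d))}.
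\]
Thus Lemma~\ref{lem:embed} applies with some $b=q^{O_h(q+d)}$, provided $C_h$ is large enough.
\end{proof}

\subsection{Counting blowups}
For a box $U=U_1\times\dots\times U_h$ of vertex sets, let $\kappa(U)$ be the proportion of its tuples that are cliques, and let $\Psi(U)=\kappa(U)|U|^\tau$. This is a power of the energy used in \cite{FWZ}. Let $\Psi^*(U)$ be the maximum of $\Psi$ over boxes contained in $U$, or zero if $U$ is empty. For $z\in U_h$, put
\[
U^z=(U_1\cap N(z))\times\dots\times(U_{h-1}\cap N(z))\times U_h.
\]

\begin{lemma}\label{lem:step}
Let $C_1=16h^2100^h$, $M\ge8$, and $T\ge C_1\log M$. Suppose $\Psi(U)=\Psi^*(U)$ and $\kappa(U)\ge2/M$. Then at least $M^{-h}|U_h|$ vertices $z\in U_h$ satisfy
\[
\Psi^*(U^z)\ge\Big(1-\frac{C_1\log M}T\Big)\Psi(U).
\]
\end{lemma}
\begin{proof}
Put $L=\log M$ and $\eps=C_1L/(4T)\le1/4$. Let $\pi$ be the uniform measure on the cliques in $U$. Each point has measure at most $M/(2|U|)$, and for every box $B\subseteq U$,
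\begin{equation}\label{eq:energy}
\pi(B)=\frac{\Psi(B)}{\Psi(U)}\big(|B|/|U|\big)^{1-\tau}.
\end{equation}
So $\pi$ is $T$-balanced, and Lemma~\ref{lem:marginal} applies. For $\mathbf x\in U$, let
\[
Z(\mathbf x)=\E_{z\in U_h}\prod_{i<h}\Gamma_{hi}^{x_i}(z).
\]
For uniform $\mathbf x$, Lemma~\ref{lem:product} applies to $Z$ with $D=100^{h-1}$. Part (a) gives $\E_{\mathbf x}Z\le M^{h^2/T}$. Part (b) gives $\pi(Z<1-Ds/T)\le Me^{-s}$ for $s\ge L$. Integrating the latter bound,
\begin{equation}\label{eq:mean}
\E_\pi Z\ge1-\frac DT\Big(L+\int_L^\infty Me^{-s}\,ds\Big)=1-\frac{D(L+1)}T\ge1-\eps.
\end{equation}

Now fix $z$. The function $u_i^z(x)=\Gamma_{hi}^x(z)$ on $U_i$ is at most $M$ and is supported on $N(z)$. Define
\[
\theta(z)=\frac{\Psi^*(U^z)}{\Psi(U)}\le1\qquad\text{and}\qquad a(z)=M^{h\tau}\prod_{i<h}\|u_i^z\|_1^{1-\tau}.
\]
By \eqref{eq:energy}, Lemma~\ref{lem:layer} applies to $\Lambda(u_1,\dots,u_{h-1})=\E_\pi\prod_{i<h}u_i(x_i)\one_{N(z)}(x_i)$ with $\lambda=\theta(z)$. It gives $\E_\pi\prod_{i<h}u_i^z(x_i)\le\theta(z)a(z)$. Averaging over $z$ and using \eqref{eq:mean}, we get $\E_z[\theta a]\ge1-\eps$. On the other hand, by concavity,
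\[
\E_za\le M^{h\tau}(\E_{\mathbf x}Z)^{1-\tau}\le e^{2h^2L/T}\le1+\eps.
\]
Hence $\E_z[(1-\theta)a]\le2\eps$, so the vertices with $\theta<1-4\eps$ contribute at most $1/2$ to $\E_za$. As $\E_za\ge3/4$, the others contribute at least $1/4$. Since $a\le2M^{h-1}$, they make up a proportion at least $1/(8M^{h-1})\ge M^{-h}$ of $U_h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Take $M=2\gamma^{-2}\le\gamma^{-3}$ and $T=6hC_1k$. Then
\[
\alpha:=\frac{C_1\log M}T\le\frac{\log(1/\gamma)}{2hk}\le\frac12,\qquad\text{so}\qquad(1-\alpha)^{hk}\ge e^{-2\alpha hk}\ge\gamma.
\]
Start with a box $U$ that maximizes $\Psi$ inside $B=V_1\times\dots\times V_h$. Choose the $hk$ entries of the lists in a fixed order. To choose an entry of the $i$th list, take any vertex $z\in U_i$ given by Lemma~\ref{lem:step}, with $i$ in the role of $h$. Then replace $U$ by a box maximizing $\Psi$ inside $U^z$. Every vertex of $U_i$ remains adjacent to all entries already chosen for the other lists, so the result is a homomorphic copy.

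At all times $\Psi(U)\ge(1-\alpha)^{hk}\gamma|B|^\tau\ge\gamma^2|B|^\tau$. This implies $\kappa(U)\ge\gamma^2=2/M$, so the lemma does apply. It also implies $|U_i|\ge\gamma^{4T}|V_i|$ for all $i$. Each entry of the $i$th list thus has at least $\gamma^{3h+4T}|V_i|$ choices, and $(\gamma^{3h+4T})^{hk}=\gamma^{O_h(k^2)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nikiforov}]
Put $\gamma'=h^{-h}\gamma$. A random partition gives disjoint sets $V_1,\dots,V_h$ with at least $\gamma'n^h$ copies of $H$ whose $i$th vertex lies in $V_i$ for all $i$. In particular $|V_i|\ge\gamma'n$. Joining $V_i$ completely to $V_j$ for each nonedge $ij$ of $H$ produces a $\gamma'$-inflation of $K_h$. Let $k=\lceil\log n/(16C\log(1/\gamma'))\rceil$, with $C$ from Proposition~\ref{prop:count}. If $c$ is small enough, then $k\ge\log(1/\gamma')$, $(\gamma')^{4Ck}\ge n^{-1/2}$, and $hk^2/(\gamma'n)<n^{-1/2}$. So a proportion at least $n^{-k/2}$ of $\prod_iV_i^{2k}$ consists of homomorphic copies of $K_h[2k]$. The proportion in which some list has fewer than $k$ distinct entries is at most $\sum_i(k^2/|V_i|)^k<n^{-k/2}$. Any remaining copy yields $H[k]$ in the original graph.
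\end{proof}

\subsection{Embedding degenerate graphs}
\begin{proof}[Proof of Lemma \ref{lem:embed}]
Write $V=V(G)$. We proceed in four steps.

\smallskip\noindent\emph{Step 1: target sets.}
Let $tN^{hs}$ be the number of homomorphic copies of $K_h[s]$, and choose one, $(L_1,\dots,L_h)$, uniformly at random. Let $U_i$ be the common neighborhood of all lists other than $L_i$. For a tuple $P$ of at most $d$ vertices, put $\phi_i(P)=|N(P)\cap U_i|/N$. Call $P$ \emph{$i$-admissible} if its entries lie in $N(L_i)$. In that case $L_i\subseteq N(P)\cap U_i$, so $\phi_i(P)>0$. Every tuple of at most $d$ vertices from $\bigcup_{\ell\ne i}U_\ell$ is $i$-admissible.

Fix $P$ and the lists other than $L_i$. At most $(\phi_i(P)N)^s$ choices of $L_i$ complete a homomorphic copy and make $P$ admissible. Hence $\one_{P\text{ is }i\text{-admissible}}\,\phi_i(P)^{-s}$, read as zero for inadmissible $P$, has expectation at most $1/t$. Since $h(d+1)/t\le b^s$, we can fix the lists so that
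\[
\E_{P\in V^m}\big[\one_{P\text{ is }i\text{-admissible}}\,\phi_i(P)^{-s}\big]\le b^s\qquad\text{for all }i\in[h],\ 0\le m\le d.
\]
The case $m=0$ gives $|U_i|\ge N/b$. Looking at a single term shows that every $i$-admissible $P$ has $\phi_i(P)\ge N^{-1/8}/b\ge N^{-1/4}$. Finally, if the entries of $P$ are independent, and each is uniform on some $U_\ell$ with $\ell\ne i$, then
\begin{equation}\label{eq:negative}
\E\,\phi_i(P)^{-8d}\le b^{s+d}=b^{9d}.
\end{equation}

\smallskip\noindent\emph{Step 2: reserving vertices.}
For $i$-admissible $P$, the \emph{rank} of $(i,P)$ is the integer $k\ge1$ with $4^{-k}<\phi_i(P)\le4^{1-k}$. Give each vertex of $G$ an independent label, equal to $k\ge1$ with probability $2^{-k}$. Let $Q_i(P)$ consist of the vertices in $N(P)\cap U_i$ whose label is the rank of $(i,P)$. Its expected size is at least $\frac12\phi_i(P)^{3/2}N\ge\frac12N^{5/8}$. By Chernoff's bound, it has less than half its expected size with probability at most $\exp(-N^{5/8}/16)$. This is smaller than $N^{-d-1}$ because $N\ge b^8$, and there are at most $N^{d+1}$ pairs $(i,P)$. So we can fix labels for which
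\begin{equation}\label{eq:pool}
|Q_i(P)|\ge\tfrac14\phi_i(P)^{3/2}N\qquad\text{whenever $P$ is $i$-admissible.}
\end{equation}

\smallskip\noindent\emph{Step 3: a moment bound.}
This step is Lee's comparison argument \cite{Lee}. Let $F$ be the graph to be embedded. Fix a proper coloring $i\colon V(F)\to[h]$, and an ordering in which each vertex $v$ has a tuple $P_v$ of at most $d$ earlier neighbors. A \emph{procedure} chooses images $f(v)\in U_{i(v)}$ in this order, by specifying a distribution for $f(v)$ for every possible sequence of earlier images. Put $\phi_v=\phi_{i(v)}(f(P_v))$. Call the procedure \emph{tame} if these distributions give each vertex probability at most $8/(\phi_v^2N)$.

Let $\Sigma$ be the supremum of $\E\phi_v^{-4d}$ over all tame procedures and all $v$. By Step 1, $1\le\Sigma\le N^d$. Fix a tame procedure and a vertex $v$. Modify the procedure so that each $u\in P_v$ is mapped uniformly into $U_{i(u)}$, and write $\widetilde\E$ for the new expectation. The modified procedure is tame, since $|U_{i(u)}|\ge\phi_uN$. Under it the images of $P_v$ are independent, so \eqref{eq:negative} applies. The original probability of any outcome is at most $\prod_{u\in P_v}8\phi_u^{-2}$ times its modified probability. By the Cauchy--Schwarz and H\"older inequalities,
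\[
\E\phi_v^{-4d}\le8^d\big(\widetilde\E\phi_v^{-8d}\big)^{1/2}\Big(\widetilde\E\prod_{u\in P_v}\phi_u^{-4}\Big)^{1/2}\le8^db^{9d/2}\Sigma^{1/2}.
\]
Taking the supremum gives $\Sigma\le(64b^9)^d$. Consequently, every tame procedure satisfies
\begin{equation}\label{eq:tame}
\E\phi_v^{-2}\le\Sigma^{1/(2d)}\le b^5\qquad\text{for all }v.
\end{equation}

\smallskip\noindent\emph{Step 4: the embedding.}
Put $Q_v=Q_{i(v)}(f(P_v))$. If at least half of $Q_v$ is unused, choose $f(v)$ uniformly from the unused part. Otherwise choose it uniformly from $Q_v$. This always produces a homomorphism, and by \eqref{eq:pool} the procedure is tame. By \eqref{eq:tame}, some outcome has $\sum_v\phi_v^{-2}\le b^5n$.

In this outcome, a vertex $v$ is mapped to label $k$ only if $(i(v),f(P_v))$ has rank $k$, in which case $\phi_v^{-2}\ge16^{k-1}$. So at most $16^{1-k}b^5n$ host vertices of label $k$ are ever used. For each such $v$, however, \eqref{eq:pool} gives
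\[
|Q_v|\ge\tfrac148^{-k}b^8n>2\cdot16^{1-k}b^5n.
\]
Thus at least half of $Q_v$ is unused at every step, and $f$ is injective.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
We have not optimized the dependence on the chromatic number. Because of the recursion for $R_j$, our constant $C_h$ grows faster than exponentially, and \eqref{eq:CL} is the better bound when $q$ is fixed and $h$ is large. It would be interesting to know whether Theorem~\ref{thm:main} holds with $C_h$ polynomial in $h$.

If $F$ is triangle-free but not bipartite, the standard bound $r(F;q)>2^q$ can replace \eqref{eq:triangle} in the proof of Corollary~\ref{cor:tight}. Our upper bound on $\log r(F;q)$ is then tight up to a constant depending on $h$ when $d\ge q$, and up to a factor $O_h(\log q)$ in general. Closing this gap would require knowing the order of $\log r(C_5;q)$; see \cite{Steiner} for a superexponential lower bound on $r(C_5;q)$.

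Finally, Proposition~\ref{prop:count} requires $k\ge\log(1/\gamma)$. This costs nothing in the Ramsey problem, but it means that Corollary~\ref{cor:nikiforov} does not reach polynomially small densities, as the triangle-free theorem of \cite{GHW} does. In particular, we do not prove that a $K_{k,k,k}$-free graph on $n$ vertices has at most $n^{3-\Omega(1/k)}$ triangles. Nor do we know whether Mubayi's hypergraph version of Nikiforov's theorem \cite{Mubayi} holds with logarithmic dependence on the density.

\end{document}
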